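\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\1{{\bf 1}}
\def\d{\,\mathrm{d}}
\def\G{\Gamma}
\def\pa{\partial}
\def\na{\nabla}
\def\vep{\varepsilon}
\def\vphi{\varphi}
\def\cC{\mathcal{C}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cN{\mathcal{N}}
\def\fL{\mathfrak{L}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Analytic Free Boundaries in Nonlocal Obstacle Problems]{Analyticity of the Free Boundary in the Obstacle Problem for Nonlocal Operators}
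\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary in the obstacle problem for an integro-differential operator of order $2s$ is smooth, Gevrey, or analytic near regular points whenever the kernel and the obstacle are. The kernel need not be homogeneous or symmetric, and a drift is allowed. For even kernels, obstacles of class $C_*^{\theta+s}$ give free boundaries of class $C_*^\theta$ for every $\theta>1$.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper concerns the smoothness of the free boundary in obstacle problems for integro-differential operators. We show that quotients of solutions vanishing outside a Lipschitz domain depend holomorphically on the operator, in a H\"older norm up to the boundary. From this we deduce that the free boundary is analytic near regular points if the kernel and the obstacle are analytic.

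\subsection{The Nonlocal Obstacle Problem}
Fix $n\geq2$ and $s\in(0,1)$. Given an obstacle $\vphi$, we consider solutions $v$ of
\begin{equation}\label{obstacle}
\min\{Lv,\,v-\vphi\}=0\quad\text{in }\R^n,
\end{equation}
and we set
\[
w:=v-\vphi,\qquad \Omega:=\{w>0\},\qquad \G:=\pa\Omega .
\]
The set $\G$ is the \emph{free boundary}. Throughout, $v$ and $\vphi$ are bounded and continuous. We only use that, near the point under study, $w\ge0$ and $Lv=0$ in $\Omega$ in the sense of distributions. The operator is
\begin{equation}\label{L}
Lf(x):=\int_{\R^n}\big(f(x)-f(x+y)+\na f(x)\cdot y\,\1_{\{|y|<r\}}\big)K(y)\d y+b_r\cdot\na f(x),
\end{equation}
where $b\in\R^n$ and $b_r:=b+\int_{\{r\le|y|<1\}}yK(y)\d y$, so that \eqref{L} does not depend on $r\in(0,1]$. We always assume that, for positive constants $\lambda,\Lambda,\Lambda_k$,
\begin{equation}\label{K}
K(y)\geq\lambda|y|^{-n-2s},\qquad |D^kK(y)|\le\Lambda_k|y|^{-n-2s-k}\quad\forall k\geq0,\qquad |b_r|\le\Lambda r^{1-2s}\quad\forall r\le 1.
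\end{equation}
Examples are $(-\Delta)^s$, the operator $(-\Delta)^s+b\cdot\na$ for $s\ge1/2$, strictly stable operators with smooth positive spectral density (symmetric or not), and the operator with kernel $(2+\sin\log|y|)|y|^{-n-2s}$.

The letter $\cC$ stands for $C^\infty$ or for one of the Gevrey classes $G^\tau$, $\tau\ge1$, of functions with $|D^kf|\le C^{k+1}k!^\tau$ locally. Thus $G^1$ is the class of analytic functions. Every kernel satisfying \eqref{K} is said to be of class $C^\infty$, and it is of class $G^\tau$ if one can take $\Lambda_k=C^{k+1}k!^\tau$. For a homogeneous kernel, this means that its restriction to the sphere is of that class. We write $C_*^a$ for the H\"older--Zygmund space, which is the usual H\"older space $C^a$ when $a\notin\N$.

\begin{definition}\label{def: regular}
Let $K$ be even and $b=0$. A point $x_0\in\G$ is \emph{regular} if, near $x_0$, the functions $v$ and $\vphi$ are $C^1$ and $\Omega$ is the epigraph of a $C^{1,\sigma}$ function for some $\sigma>0$, and
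\[
\limsup_{r\to0}\,r^{-1-s}\sup_{B_r(x_0)}w>0 .
\]
\end{definition}

This is the usual notion. Indeed, suppose that $\vphi\in C^3_c(\R^n)$ and $v\to0$ at infinity. Then $v\in C^{1+s}$, and each $x_0\in\G$ either is regular or satisfies $\sup_{B_r(x_0)}w\le Cr^{1+s+\vep}$ for some $\vep>0$. See \cite{CSS} for the fractional Laplacian, \cite{CRS} for homogeneous kernels, and \cite{RW} for all even kernels comparable to $|y|^{-n-2s}$.

\subsection{Main Results and Current Literature}
Our first result concerns even kernels.

\begin{theorem}\label{thm: main}
Let $K$ be even, let $b=0$, and let $x_0$ be a regular point of $\G$.
\begin{enumerate}
\item[(i)] If $K$ is of class $\cC$ and $\vphi$ is of class $\cC$ near $x_0$, then $\G$ is of class $\cC$ near $x_0$. In particular, $\G$ is analytic near $x_0$ if $K$ and $\vphi$ are analytic.
\item[(ii)] If $\theta>1$ and $\vphi\in C_*^{\theta+s}$ near $x_0$, then $\G\in C_*^\theta$ near $x_0$.
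\end{enumerate}
\end{theorem}

Without symmetry, the order of vanishing of $w$ may change along $\G$. The first conclusion nevertheless persists.

\begin{theorem}\label{thm: general}
Let $L$ satisfy \eqref{K} and let $x_0\in\G$. Assume that, near $x_0$, the function $v$ is $C^1$ and $\Omega$ is the epigraph of a $C^1$ function. Let $\nu$ be the inner normal at $x_0$, and assume that for some $0<\kappa<\min\{1,2s\}$,
\begin{equation}\label{nondeg}
\limsup_{r\to0}\,r^{-1-\kappa}\sup_{B_r(x_0)}w>0\qquad\text{and}\qquad \pa_\nu w(x)\geq-C|x-x_0|\quad\text{near }x_0 .
\end{equation}
If $K$ is of class $\cC$ and $\vphi$ is of class $\cC$ near $x_0$, then $\G$ is of class $\cC$ near $x_0$.
\end{theorem}

The second condition in \eqref{nondeg} holds whenever $v$ is semiconvex, because $\na w=0$ on $\G$. This is the case for the decaying solution of \eqref{obstacle} when $\vphi\in C^{1,1}(\R^n)$, as one sees by comparing $v$ with $\frac12(v(\cdot+y)+v(\cdot-y))+C|y|^2$; see \cite{S}. For instance, Theorem~\ref{thm: general} applies at the regular points for $(-\Delta)^{1/2}+b\cdot\na$. At these points, by \cite{FR}, $\G$ is $C^{1,\sigma}$ and $\sup_{B_r(x_0)}w$ is comparable to $r^{1+\kappa}$ with $\kappa=\frac12+\frac1\pi\arctan(b\cdot\nu)$.

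For the fractional Laplacian, Jhaveri and Neumayer \cite{JN} proved that $\vphi\in C^{m,\beta}$ with $m\ge4$ gives $\G\in C^{m-1,\alpha}$ for some $\alpha>0$. Independently, Koch, R\"uland, and Shi \cite{KRS} obtained smoothness and analyticity. Both papers use the extension to $\R^{n+1}$, as do the earlier works \cite{DS,KPS} on $s=1/2$. For even \emph{homogeneous} kernels, Abatangelo and Ros-Oton \cite{AR} proved $C^\infty$ regularity. They also proved that $\vphi\in C^{\theta+s}$ gives $\G\in C^\theta$ if $\theta>2$ and $\theta,\theta\pm s\notin\N$. Barrios, Ros-Oton, and Weidner \cite{BRW} gave a second proof of $C^\infty$ regularity for these kernels. In the presence of a drift, Kukuljan \cite{Ku} obtained $C^\infty$ regularity for irrational $s>1/2$.

To our knowledge, the following consequences of Theorems~\ref{thm: main} and~\ref{thm: general} are new.
\begin{itemize}
\item The free boundary is analytic for general analytic kernels, for which no extension is available.
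\item It is smooth for inhomogeneous kernels, for nonsymmetric kernels, and for drifts with any $s\ge1/2$. In the inhomogeneous case and for the critical drift, the known regularity was $C^{1,\sigma}$ \cite{RW,FR}.
\item Already for the fractional Laplacian, it is Gevrey for Gevrey obstacles, and the restrictions on $\theta$ in \cite{AR} are not needed.
\end{itemize}
In one respect \cite{AR} is more general: it allows kernels of finite smoothness, which we do not consider.

The methods of \cite{JN,AR,Ku} expand solutions in powers of the distance $d$ to $\G$. For inhomogeneous kernels, not even the first term of such an expansion need exist, since the quotient of a solution by $d^s$ can be discontinuous at the boundary \cite{RW}. We use no expansion. As in \cite{DS,JN,AR}, we start from the fact that the slope of $\G$ is the boundary value of $-\pa_iw/\pa_nw$. We slide the domain along its own boundary by maps $\Theta_t$. This replaces $L$ by a conjugate operator, which is close to $L$ when $\Theta_t$ is close to the identity in a Lipschitz-type norm. Proposition~\ref{prop: holomorphic} shows that the quotient depends holomorphically on this operator in $C^\beta$. The gain of $\beta$ derivatives yields smoothness by iteration, and analyticity by absorption.

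The difficulty is that perturbing the operator changes the rate at which positive solutions decay at the boundary. We therefore write the perturbed solution as $Ue^\rho$, where $U$ is the unperturbed one, and solve for $\rho$ in a space that allows logarithmic growth. This is in the spirit of Ruelle's theorem on the analyticity of Lyapunov exponents \cite{Ru}.

Several other ingredients are borrowed. The use of a parameter-dependent change of variables to prove analyticity goes back to Angenent \cite{An}, and it is combined with a hodograph--Legendre transform in \cite{KRS}. The quantities $\eta^k\pa^k\gamma$ that it produces are those of Kato \cite{Ka}. Tangential increments of the quotient are used in \cite{BRW}. Lemmas~\ref{lem: comparison}, \ref{lem: signed}, and~\ref{lem: holder} are variants of the boundary Harnack principle of Bogdan \cite{Bo}, and we follow the approach of Ros-Oton and Serra \cite{RS2}.

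\subsection{Organization}
Section~\ref{sec: prelim} contains notation and basic estimates for $L$. The holomorphic boundary Harnack estimate is proved in Section~\ref{sec: holo}, assuming a Schauder estimate that is established in Section~\ref{sec: schauder}. In Section~\ref{sec: main}, we prove Theorem~\ref{thm: main}(i) and Theorem~\ref{thm: general}. Section~\ref{sec: low} treats obstacles of finite regularity. Three technical lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec: prelim}

\subsection{Notation and Terminology}
We write $x=(x',x_n)$, and $B_r\subset\R^n$ and $B'_r\subset\R^{n-1}$ are balls centered at the origin. The space of bounded Lipschitz functions is $\Lip$. We write $f\approx g$ if $cg\le f\le Cg$. The \emph{tail} of $f$ is
\[
T(f;z,r):=r^{2s}\int_{\R^n}\frac{|f(y)|}{(r+|y-z|)^{n+2s}}\d y,\qquad T(f):=T(f;0,1).
\]
It changes by a bounded factor if $r$ does, or if $z$ is moved by $Cr$. Conditions \eqref{K} are preserved under rescaling a ball of bounded radius to $B_1$, with uniform constants. Estimates stated at unit scale will therefore be used on all such balls.

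Throughout, $D$ is a bounded Lipschitz domain and $d(x):=\dist(x,\R^n\setminus D)$. Constants may depend on $D$ and $L$. For $x\in D$, let $f_x(y):=f(x+d(x)y/8)$ and
\[
|f|_{a,x}:=\|f_x\|_{C^a(B_1)},\qquad |f|^*_{a,x}:=\|f_x\|_{C^a(B_4)},\qquad T_x(f):=T(f;x,d(x)).
\]
By covering, $|f|^*_{a,x}$ is controlled by the norms $|f|_{a,y}$ with $|y-x|<d(x)/2$. Let $\cV$ be the space of continuous functions on $\R^n$ that vanish outside $D$ and belong to $C^{1+s}_{\rm loc}(D)$. The maximum principle holds in $\cV$, because $Lu>0$ at a positive maximum of $u$. The exterior cone condition gives
\begin{equation}\label{exterior}
\int_{\R^n\setminus D}K(y-x)\d y\ge c\,d(x)^{-2s}\qquad\forall x\in D.
\end{equation}

Let $\mathbf d\approx d$ be a regularized distance, with $|D^k\mathbf d|\le C_kd^{1-k}$ in $D$. Fix a mollifier $\vartheta$ with support so small that $\mathbf d(x)|y|\le d(x)/8$ on $\supp\vartheta$, and set
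\[
f^*(x):=\int f(x-\mathbf d(x)y)\vartheta(y)\d y .
\]
Then $f^*=f$ outside $D$. If $0<a\le1$ and $[f]_{C^{0,a}(\R^n)}\le1$, then
\begin{equation}\label{star}
[f^*]_{C^{0,a}(\R^n)}\le C,\qquad |f^*-f|\le Cd^a,\qquad |D^kf^*|\le C_kd^{a-k}\ \text{ in }D\quad\forall k\geq1 .
\end{equation}

A map $F$ defined on a ball of a Banach space is \emph{of class $\cC$} if each of its derivatives is bounded and, when $\cC=G^\tau$, $\|D^kF\|\le C^{k+1}k!^\tau$. We shrink the ball whenever convenient, and we use the following standard facts.
\begin{enumerate}
\item[(F1)] The class $\cC$ is stable under composition and bounded bilinear products (cf.\ \eqref{faa}). It contains all bounded holomorphic maps.
\item[(F2)] A family of maps of class $\cC$ with uniform bounds defines a map of class $\cC$ into the space of bounded families. It may also be integrated against a finite measure.
\item[(F3)] If $\Phi$ is of class $\cC$ on a ball of $\R^N$, then $A\mapsto\Phi\circ A$ is of class $\cC$ in the norm of $\Lip$, on functions $A$ with values in a smaller ball.
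\end{enumerate}
Here (F2) follows from Taylor's formula. For (F3), the $k$th derivative is $D^k\Phi\circ A$, whose Lipschitz norm involves only $D^k\Phi$ and $D^{k+1}\Phi$.

\subsection{Basic Regularity Results for $L$}

\begin{lemma}[Interior Regularity]\label{lem: interior}
If $f$ is bounded and $Lf=g$ in $B_2$ in the sense of distributions, then
\[
\|f\|_{C^{1+s}(B_1)}\le C\big(\|g\|_{C^{1-s}(B_2)}+T(f)\big).
\]
If $g$ is smooth in $B_2$, then so is $f$.
\end{lemma}

\begin{proof}
Let $\chi\in C^\infty_c(B_2)$ equal $1$ on $B_1$, with $0\le\chi\le1$, and let $\mathfrak m(\eta)$ be the symbol of \eqref{L} with $K\chi$ in place of $K$. For $|\eta|\ge1$, use \eqref{L} with $r\approx1/|\eta|$ and rescale. Differentiating under the integral for $|y|\lesssim r$ and integrating by parts for $|y|\gtrsim r$, we obtain from \eqref{K} that $|D^k\mathfrak m|\le C_k|\eta|^{2s-k}$. Also, $\operatorname{Re}\mathfrak m\geq c|\eta|^{2s}$. Thus $L$ is an elliptic operator with symbol in $S^{2s}_{1,0}$, plus a convolution with a smooth function whose derivatives are $O((1+|y|)^{-n-2s})$. A parametrix maps $C_*^a$ to $C_*^{a+2s}$ for every $a$ \cite[Chapter 13, Section 8]{T}, and the lemma follows.
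\end{proof}

For a map $\xi:\R^n\to\R^n$ with small Lipschitz constant, we always write
\[
\Theta:=\mathrm{Id}+\xi\qquad\text{and}\qquad L_\xi f:=\big[L(f\circ\Theta^{-1})\big]\circ\Theta .
\]
The next lemma is proved in the Appendix.

\begin{lemma}[Change of Variables]\label{lem: change}
Let $K$ be of class $\cC$. Equip maps $\xi$, modulo constants, with the norm $\|\na\xi\|_{L^\infty(\R^n)}+\|\na\xi\|_{C^2(B_4)}$. Then $\xi\mapsto L_\xi$ is of class $\cC$ near $0$, with values in the bounded operators from the space with norm $\|f\|_{C^{1+s}(B_4)}+T(f)$ to $C^{1-s}(B_1)$. The bounds depend only on $n$, $s$, and the constants in \eqref{K}.
\end{lemma}

\begin{corollary}\label{cor: Lf}
If $K$ is of class $\cC$, and $f$ is bounded on $\R^n$ and of class $\cC$ in an open set, then $Lf$ is of class $\cC$ in that set.
\end{corollary}

\begin{proof}
After rescaling, let $f$ be of class $\cC$ in $B_5$, and let $\eta\in C_c^\infty(B_3)$ equal $1$ on $B_1$. For small $t\in\R^n$ and $x\in B_1$, we have $Lf(x+t)=L_{t\eta}\big(f\circ(\mathrm{Id}+t\eta)\big)(x)$. The right-hand side is of class $\cC$ in $t$.
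\end{proof}

Rescaling Lemma~\ref{lem: interior}, and Lemma~\ref{lem: change} with $\xi=0$, we find for $x\in D$ that
\begin{equation}\label{scaled}
|f|_{1+s,x}\le C\big(d(x)^{2s}|Lf|^*_{1-s,x}+T_x(f)\big),\qquad d(x)^{2s}|Lf|_{1-s,x}\le C\big(|f|^*_{1+s,x}+T_x(f)\big).
\end{equation}

\begin{lemma}[Dirichlet Problem]\label{lem: dirichlet}
There is $\vep_0\in(0,s/2)$ with the following property. If $|g|_{1-s,x}\le Nd(x)^{\vep_0-2s}$ in $D$, then $Lu=g$ in $D$ has a unique solution $u=:L^{-1}g$ in $\cV$, and $|u|\le CNd^{\vep_0}$.
\end{lemma}

\begin{proof}
Fix $x\in D$, and let $r:=d(x)/2$ and $f:=(\mathbf d/\mathbf d(x))^\vep$ with $\vep<s/2$. Then $r|\na f|+r^2|D^2f|\le C\vep$ in $B_r(x)$, while $f(y)\le1+C\vep(|y-x|/r)^s$ outside $B_r(x)$. Moreover, $f=0$ outside $D$. By \eqref{exterior}, $Lf(x)\ge(c-C\vep)r^{-2s}$. Hence $L\mathbf d^{\vep_0}\ge cd^{\vep_0-2s}$ for small $\vep_0$.

Consider the norms $\sup_xd(x)^{-\vep_0}|u|_{1+s,x}$ on $\cV$ and $\sup_xd(x)^{2s-\vep_0}|g|_{1-s,x}$. By \eqref{scaled} and the barrier, $L$ is bounded and bounded below between the corresponding Banach spaces. This holds uniformly for all convex combinations of $L$ and $(-\Delta)^s$. The operator $(-\Delta)^s$ is onto: for compactly supported $g$ the Green potential lies in $\cV$, since Lipschitz domains are regular, and the general case follows by exhaustion. The method of continuity concludes the proof.
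\end{proof}

\begin{lemma}[Comparison]\label{lem: comparison}
Let $p$ be bounded and continuous. Assume that $p$ is locally $C^{1+s}$ in $\{p>0\}\cap B_1$ and that $Lp\le N$ there, with $N\geq0$.
\begin{enumerate}
\item[(a)] We have $p\le C(T(p_+)+N)$ in $B_{3/4}$.
\item[(b)] There is $c_0>0$ with the following property. Let $q\ge0$, $q\not\equiv0$, be bounded and continuous. Assume that $q$ is locally $C^{1+s}$ in $\{p>0\}\cap B_1$ and that $Lq\ge-c_0T(q)$ there. Then
\[
p\le C\,\frac{T(p_+)+N}{T(q)}\,q\quad\text{in }B_{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We argue as in \cite{CS}. Suppose that $p(x)(1-|x|^2)^n$ has a positive maximum $M$ over $\overline B_1$ at $\bar x$. Let $\ell:=1-|\bar x|^2$ and $r:=\vep\ell$ with $\vep\le1/4$. The function $M(1-|x|^2)^{-n}$ touches $p$ from above at $\bar x$, and its derivatives of order $k\le2$ are at most $Cp(\bar x)\ell^{-k}$ in $B_r(\bar x)$. So \eqref{L} gives
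\[
N\ge Lp(\bar x)\ge(c-C\vep)\,p(\bar x)r^{-2s}-Cr^{-n-2s}T(p_+).
\]
Fixing $\vep$ small, we get $M=p(\bar x)\ell^n\le C(T(p_+)+N)$.

(b) Normalize $T(p_+)+N=1$, so that $p\le C_1$ in $B_{3/4}$. Let $\psi\ge0$ be smooth, with $\psi=0$ in $B_{1/2}$ and $\psi=1$ outside $B_{5/8}$, and set $\tilde p:=p_+\1_{B_{3/4}}-C_1\psi$. Then $L\tilde p\le C$ in $E:=\{p>0\}\cap B_{5/8}$, and $\tilde p\le0$ outside $E$. If $F:=Mq-\tilde p$ is negative somewhere, with $M>0$, then it has a global minimum at some $x\in E$. Since $F(y)-F(x)\ge F_+(y)$ and $F_+\ge Mq-p_+$,
\[
-Mc_0T(q)-C\le LF(x)\le-cT(F_+)\le-cMT(q)+C .
\]
With $c_0:=c/2$, this forces $MT(q)\le C$. So $\tilde p\le Mq$ when $M=2C/T(q)$.
\end{proof}

From now on, fix $\zeta\in C_c^\infty(D)$ with $\zeta\ge0$ and $\zeta\not\equiv0$, and set
\[
U:=L^{-1}\zeta,\qquad m(z,r):=T(U;z,r),\qquad r_0:=\dist(\supp\zeta,\pa D).
\]

\begin{lemma}[Growth of $U$]\label{lem: U}
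There is $\delta\in(0,s)$ such that, for $x,y\in D$, $z\in\pa D$, and $0<r\le R\le2\diam D$,
\begin{gather}
U(x)\approx T_x(U),\qquad |U|^*_{1+s,x}\le CU(x),\qquad |1/U|_{1+s,x}\le C/U(x),\label{U1}\\
\sup_{B_r(z)}U\le Cm(z,r),\qquad m(z,R)\le C(R/r)^{2s-\delta}m(z,r),\label{U2}\\
U(y)\le CU(x)\big(1+|x-y|/d(x)\big)^{2s-\delta},\qquad cd^{2s-\delta}\le U\le Cd^{\vep_0}.\label{U3}
\end{gather}
Moreover, $L\sqrt U\ge c\sqrt U\,d^{-2s}$ in $D$.
\end{lemma}

\begin{proof}
We have $U\ge0$ by the maximum principle. Lemma~\ref{lem: comparison}(a) gives the first bound in \eqref{U2} for $r\le r_0/2$, and this bound is trivial for larger $r$. Lemma~\ref{lem: comparison}(b) in $B_{d(x)}(x)$, with $q=U$ and $p$ a bump function, gives $U\ge cT_x(U)$ in $B_{d(x)/2}(x)$. Together with \eqref{scaled}, these bounds give \eqref{U1}.

The set $D\cap B_r(z)$ contains a ball of radius $cr$, so $\int_{B_r(z)}U\ge cr^nm(z,r)$. The function $F(r):=r^{-2s}m(z,r)=\int U(y)(r+|y-z|)^{-n-2s}\d y$ therefore satisfies
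\[
F(r)-F(2r)\ge cr^{-n-2s}\int_{B_r(z)}U\ge cF(r).
\]
Iterating proves the second bound in \eqref{U2}. Taking $z$ closest to $x$, and recalling Lemma~\ref{lem: dirichlet}, we obtain \eqref{U3}. Finally,
\[
L\sqrt U(x)=\frac{\zeta(x)}{2\sqrt{U(x)}}+\int\frac{(\sqrt{U(y)}-\sqrt{U(x)})^2}{2\sqrt{U(x)}}K(y-x)\d y,
\]
and the last claim follows from \eqref{exterior}.
\end{proof}

\section{A Holomorphic Boundary Harnack Estimate}\label{sec: holo}

Fix $x_*\in D$. For $0\le\beta<1$, let $X_\beta$ and $Y_\beta$ be the Banach spaces of complex functions on $D$ with norms
\[
\|h\|_{X_\beta}:=|h(x_*)|+\sup_{x\in D}d(x)^{-\beta}|h-h(x)|_{1+s,x},\qquad \|G\|_{Y_\beta}:=\sup_{x\in D}d(x)^{2s-\beta}|G|_{1-s,x}.
\]
Since Lipschitz domains are uniform domains, integrating the gradient along curves gives (cf.\ \cite{GO})
\begin{equation}\label{chain}
|\rho(x)-\rho(y)|\le C\|\rho\|_{X_0}\log\Big(1+\frac{|x-y|}{\min\{d(x),d(y)\}}\Big),\qquad \|h\|_{C^\beta(\overline D)}\le C\|h\|_{X_\beta}\quad(\beta>0).
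\end{equation}
Products such as $Uh$ are extended by zero outside $D$.

We consider complex linear operators $P$ that act on functions with finite tail whose restriction to $D$ is in $C^{1+s}_{\rm loc}(D)$. Let $\fL$ be the Banach space of those that satisfy $P1=0$ and
\[
d(x)^{2s}|Pf|_{1-s,x}\le\|P\|_\fL\big(|f|^*_{1+s,x}+T_x(f)\big)\qquad\forall x\in D .
\]
By \eqref{scaled}, $L\in\fL$. No positivity is required of the elements of $\fL$.

\begin{proposition}\label{prop: holomorphic}
There is $\beta_0\in(0,\delta/2)$ such that the following holds for $0<\beta\le\beta_0$. The map $h\mapsto L(Uh)/U$ is an isomorphism from $X_\beta$ to $Y_\beta$. Moreover, on a ball of $\fL$ centered at $L$, there are bounded holomorphic maps
\[
P\mapsto\rho_P\in X_0\qquad\text{and}\qquad P\mapsto S_P\in\mathcal B(Y_\beta,X_\beta)
\]
with $\rho_L=0$ and the following property. For every $G\in Y_\beta$, the functions $U_P:=Ue^{\rho_P}$ and $U_PS_PG$ belong to $\cV$ and satisfy
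\[
PU_P=\zeta\qquad\text{and}\qquad P(U_PS_PG)=U_PG\quad\text{in }D .
\]
\end{proposition}

The proof rests on the following estimate for $L$ itself, which we prove in Section~\ref{sec: schauder}. It is essential that $\beta=0$ is allowed.

\begin{proposition}\label{prop: schauder}
There is $\beta_0\in(0,\delta/2)$ such that the following holds for $0\le\beta\le\beta_0$. Let $u\in\cV$ and $G\in Y_\beta$ satisfy $Lu=UG$ in $D\cap B_R$, and set $h:=u/U$. Then, for each $R'<R$,
\[
|h-h(x)|_{1+s,x}\le Cd(x)^\beta\big(\|G\|_{Y_\beta}+\|u\|_{L^\infty}\big)\qquad\forall x\in D\cap B_{R'} .
\]
If $\beta>0$, then $\chi h\in X_\beta$ for every $\chi\in C_c^\infty(B_R)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop: holomorphic}]
Let $\vep:=\min\{\delta/4,\vep_0/2\}$. If $\|\rho\|_{X_0}\le c\vep$, then \eqref{chain} gives
\begin{equation}\label{exp}
|e^{\pm\rho(x)}|\le Cd(x)^{-\vep}\qquad\text{and}\qquad|e^{\rho(y)-\rho(x)}|\le\Big(1+\frac{|x-y|}{\min\{d(x),d(y)\}}\Big)^\vep .
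\end{equation}
By \eqref{U3}, $Ue^\rho h\in\cV$ for every $h\in X_0$.

\smallskip\noindent\emph{Step 1: Two holomorphic maps.}
For $x\in D$, set $E_x:=Ue^{\rho-\rho(x)}$. Let $R\ge d(x)$. Since $D$ is Lipschitz, $\int_{D\cap B_R(x)}(R/d(y))^\vep\d y\le CR^n$. So \eqref{U3} and \eqref{exp} give
\[
R^{-n}\int_{B_R(x)}|E_x|\le CU(x)(R/d(x))^{2s-\delta+\vep}.
\]
We sum over dyadic $R$, using $\vep+\beta<\delta$ and \eqref{chain}, and we use \eqref{U1} near $x$. For $h\in X_\beta$, this yields
\begin{gather*}
|E_x|^*_{1+s,x}+T_x(E_x)\le CU(x),\qquad |1/E_x|_{1+s,x}\le C/U(x),\\
|E_x(h-h(x))|^*_{1+s,x}+T_x\big(E_x(h-h(x))\big)\le CU(x)d(x)^\beta\|h\|_{X_\beta}.
\end{gather*}
For $P\in\fL$, define
\[
\mathcal F(P,\rho):=\frac{P(Ue^\rho)-\zeta}{Ue^\rho}\qquad\text{and}\qquad\mathcal A(P,\rho)h:=\frac{P(Ue^\rho h)}{Ue^\rho}-h\,\mathcal F(P,\rho).
\]
For each fixed $x\in D$, linearity of $P$ gives
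\[
\mathcal F(P,\rho)=\frac{PE_x}{E_x}-\frac{\zeta}{Ue^\rho},\qquad
\mathcal A(P,\rho)h=\frac{P\big(E_x(h-h(x))\big)}{E_x}-(h-h(x))\frac{PE_x}{E_x}+\frac{h\zeta}{Ue^\rho}.
\]
We use these expressions to estimate the norms $|\cdot|_{1-s,x}$. As $\zeta$ has compact support in $D$, we find that $\mathcal F$ and $\mathcal A$ are bounded near $(L,0)$, with values in $Y_0$ and $\mathcal B(X_\beta,Y_\beta)$ respectively. Their values at each point of $D$ are holomorphic along complex lines. By Cauchy's formula, both maps are holomorphic.

\smallskip\noindent\emph{Step 2: Inversion.}
We have $\mathcal F(L,0)=0$. Both $D_\rho\mathcal F(L,0):X_0\to Y_0$ and $\mathcal A(L,0):X_\beta\to Y_\beta$ are given by $h\mapsto L(Uh)/U$. This map is injective by the maximum principle. To see that it is onto in both cases, let $G\in Y_{\beta'}$ with $\beta'\in\{0,\beta\}$. By \eqref{U1} and \eqref{U3}, Lemma~\ref{lem: dirichlet} applies to $UG$. Proposition~\ref{prop: schauder}, with $D\subset B_{R'}$, then shows that $L^{-1}(UG)/U\in X_{\beta'}$.

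The holomorphic implicit function theorem now gives $\rho_P$ with $\mathcal F(P,\rho_P)=0$. We take $S_P:=\mathcal A(P,\rho_P)^{-1}$.
\end{proof}

\begin{remark}\label{rem: mult}
We record two consequences of \eqref{U1}, \eqref{U3}, and \eqref{chain}. First, $\|f/U\|_{Y_{\beta_0}}\le C\|f\|_{\Lip}$. Second, for each $\vep>0$, multiplication by $e^{-\rho}$ is an element of $\mathcal B(Y_{\beta+\vep},Y_\beta)$ that depends holomorphically and boundedly on $\rho$ in the ball $\|\rho\|_{X_0}<c\vep$.
\end{remark}

We apply Proposition~\ref{prop: holomorphic} to conjugates of $L$. Let $\cW$ be the space of Lipschitz maps $\xi:\R^n\to\R^n$ that vanish outside $B_2$ and are $C^3$ in $D$, with norm
\[
\|\xi\|_\cW:=\|\na\xi\|_{L^\infty(\R^n)}+\sup_D\big(d\,|D^2\xi|+d^2|D^3\xi|\big)<\infty.
\]
We call a small $\xi\in\cW$ \emph{admissible} if $\Theta(D)=D$.

\begin{corollary}\label{cor: conj}
Let $K$ be of class $\cC$, let $\zeta=0$ in $B_2$, and let $0<\beta\le\beta_0$. Then $L_\xi\in\fL$, $\rho_\xi:=\rho_{L_\xi}\in X_0$, and $S_\xi:=S_{L_\xi}\in\mathcal B(Y_\beta,X_\beta)$ are of class $\cC$ as functions of $\xi$ near $0\in\cW$. If $\xi$ is admissible, then $Ue^{\rho_\xi}=U\circ\Theta$. If, in addition, $u\in\cV$ and $L_\xi u=UF$ in $D$ with $e^{-\rho_\xi}F\in Y_\beta$, then
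\begin{equation}\label{identify}
\frac{u}{U\circ\Theta}=S_\xi\big(e^{-\rho_\xi}F\big).
\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem: change} on each ball $B_{d(x)/2}(x)$, rescaled to $B_4$. By (F2), $\xi\mapsto L_\xi\in\fL$ is of class $\cC$, and (F1) gives the first claim. If $\xi$ is admissible, then composition with $\Theta$ is a bijection of $\cV$, so $L_\xi$ is injective on $\cV$. Since $L_\xi(U\circ\Theta)=\zeta\circ\Theta=\zeta$, both identities follow from Proposition~\ref{prop: holomorphic}.
\end{proof}

\section{Schauder Estimates: Proof of Proposition~\ref{prop: schauder}}\label{sec: schauder}

In this section all functions are real, which is no restriction. We begin with a boundary Harnack inequality for functions that may change sign.

\begin{lemma}\label{lem: signed}
Let $z\in\pa D$ and $r\le r_0$, and let $u\in\cV$ satisfy $|Lu|\le Nr^{-2s}$ in $D\cap B_r(z)$. Then
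\[
m(z,r)\,\frac uU\ge c\,T(u_+;z,r)-C\big(T(u_-;z,r)+N\big)\quad\text{in }D\cap B_{r/8}(z).
\]
\end{lemma}

\begin{proof}
Rescale so that $z=0$ and $r=1$, and multiply $U$ by a constant so that $T(U)=1$. Lemma~\ref{lem: comparison}(b) with $p=-u$ and $q=U$ gives $u+AU\ge0$ in $B_{1/2}$, where $A:=C(T(u_-)+N)$. Now let $q:=(u+AU)_+$. Since $(u+AU)_-\le u_-$ vanishes in $B_{1/2}$, we have $Lq\ge-CA$ in $D\cap B_{1/4}$. Also, $T(q)\ge T(u_+)$.

Let $C_2$ be large. If $T(u_+)>C_2A$, then Lemma~\ref{lem: comparison}(b) in $B_{1/4}$, with $p=U$, gives $u+AU\ge cT(u_+)U$ in $B_{1/8}$. Otherwise, $u\ge-AU\ge(T(u_+)/C_2-2A)U$ there.
\end{proof}

\begin{lemma}\label{lem: holder}
There is $\alpha\in(0,\delta/2)$ with the following property. Let $z\in\pa D$ and $r\le r_0$, and let $u\in\cV$ satisfy $Lu=0$ in $D\cap B_r(z)$ and $T(u;z,r)\le m(z,r)$. Then there is $\bar c\in\R$ such that
\[
T(u-\bar cU;z,\varrho)\le C(\varrho/r)^\alpha m(z,\varrho)\qquad\forall\varrho\le r .
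\]
\end{lemma}

\begin{proof}
Rescale so that $z=0$ and $r=1$, drop $z$ from the notation, and put $\ell_k:=8^{-k}$. By \eqref{U2}, for any $f$ and $0\le j\le k$,
\begin{equation}\label{fartail}
T\big(f\1_{\R^n\setminus B_{\ell_{j+1}}};\ell_k\big)\le C\Big(\frac{\ell_k}{\ell_j}\Big)^{2s}T(f;\ell_j)\le C\Big(\frac{\ell_k}{\ell_j}\Big)^{\delta}\,\frac{T(f;\ell_j)}{m(\ell_j)}\,m(\ell_k).
\end{equation}
We construct nested intervals $[c_k^-,c_k^+]\subset[-M,M]$ of length $M\ell_k^\alpha$, for $k\ge1$, that contain the values of $u/U$ on $D\cap B_{\ell_k}$. Lemma~\ref{lem: signed}, applied to $\pm u$, gives $|u|\le CU$ in $B_{1/8}$. So, given $k_0$ and $\alpha$, we may take intervals centered at $0$ for $k\le k_0$, provided that $M\geq1$ is large.

Let $k\ge k_0$. The functions $u-c_k^-U$ and $c_k^+U-u$ add up to $M\ell_k^\alpha U$. One of them, call it $F$, therefore satisfies $T(F_+;\ell_k)\ge\frac12M\ell_k^\alpha m(\ell_k)$. We have $F_-\le M(\ell_j^\alpha-\ell_k^\alpha)U$ in $B_{\ell_j}$ for $1\le j\le k$, and $F_-\le|u|+MU$ everywhere. Applying \eqref{fartail} on each annulus and outside $B_{\ell_1}$, we get
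\[
T(F_-;\ell_k)\le CM\ell_k^\alpha m(\ell_k)\Big(\sum_{i\ge1}(8^{i\alpha}-1)8^{-i\delta}+\ell_k^{\delta-\alpha}\Big).
\]
The last factor is as small as we wish if $\alpha$ is small and $k_0$ is large. Lemma~\ref{lem: signed} then gives $F\ge cM\ell_k^\alpha U$ in $B_{\ell_{k+1}}$, with $c$ independent of $\alpha$, $k_0$, and $M$. Choosing $\alpha$ also so that $1-c\le8^{-\alpha}$ completes the induction.

Let $\bar c$ be the common point of the intervals. Then $|\bar c|\le M$ and $|u-\bar cU|\le M\ell_j^\alpha U$ in $B_{\ell_j}$ for $j\geq1$. By \eqref{fartail},
\[
T(u-\bar cU;\ell_k)\le C\sum_{j=0}^k\ell_j^\alpha(\ell_k/\ell_j)^\delta m(\ell_k)\le C\ell_k^\alpha m(\ell_k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop: schauder}]
Let $\beta_0:=\alpha/2$ and $r_*:=\min\{r_0,(R-R')/2\}$, and assume that $\|G\|_{Y_\beta}+\|u\|_{L^\infty}\le1$. Fix $x\in D\cap B_{R'}$ and let $\varrho:=d(x)$. If $\varrho>r_*/2$, the estimate follows from interior regularity. So let $\varrho\le r_*/2$, and let $z\in\pa D$ be closest to $x$. Note that $B_{r_*}(z)\subset B_R$.

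Set $\ell_j:=2^{-j}r_*$, and choose $J\ge0$ with $2\varrho\le\ell_J<4\varrho$. Let $\chi_j\in C_c^\infty(B_{\ell_j}(z))$ equal $1$ on $B_{\ell_j/2}(z)$, with $0\le\chi_j\le1$, and put $u_j:=L^{-1}(\chi_jUG)$. By \eqref{U2},
\[
|\chi_jUG|\le C\ell_j^\beta\sqrt{m(z,\ell_j)}\,\sqrt U\,d^{-2s}.
\]
Since $\sqrt U$ is a barrier by Lemma~\ref{lem: U}, we get $|u_j|\le C\ell_j^\beta\sqrt{m(z,\ell_j)U}$ in $\R^n$. The Cauchy--Schwarz inequality then gives
\[
T(u_j;z,\ell_j)\le C\ell_j^\beta m(z,\ell_j).
\]

Now write
\[
u=(u-u_0)+\sum_{j=0}^{J-1}(u_j-u_{j+1})+u_J .
\]
We have $L(u-u_0)=0$ in $D\cap B_{r_*/2}(z)$ and $L(u_j-u_{j+1})=0$ in $D\cap B_{\ell_j/4}(z)$. Apply Lemma~\ref{lem: holder} to each of these terms and add the results. We obtain $\bar c\in\R$ such that
\[
T(u-\bar cU;z,\varrho)\le C\Big(\varrho^\alpha+\sum_{j<J}\ell_j^\beta(\varrho/\ell_j)^\alpha+\ell_J^\beta\Big)m(z,\varrho)\le C\varrho^\beta U(x).
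\]
In $B_{\varrho/2}(x)$ we have $L(u-\bar cU)=UG$. So \eqref{scaled} gives $|u-\bar cU|_{1+s,x}\le C\varrho^\beta U(x)$, and \eqref{U1} gives $|h-\bar c|_{1+s,x}\le C\varrho^\beta$. This proves the estimate.

If $\beta>0$, integrating $|\na h|\le Cd^{\beta-1}$ along short nontangential segments shows that $h$ is bounded in $D\cap B_{R'}$ for every $R'<R$. The last claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm: main}(i) and Theorem~\ref{thm: general}}\label{sec: main}

After a rigid motion and a dilation, we may assume that $x_0=0$, that the local hypotheses hold in $B_{20}$, and that
\[
\Omega\cap B_{20}=\{x_n>\gamma(x')\}\cap B_{20},\qquad\gamma(0)=0,\qquad\na\gamma(0)=0,\qquad|\na\gamma|\le1/2 .
\]
Choose a domain $D\subset\Omega\cap B_{20}$ with $D\cap B_{10}=\Omega\cap B_{10}$. We take it of class $C^{1,\sigma}$ in the setting of Theorem~\ref{thm: main}, and of class $C^1$ otherwise. Choose $\zeta$ vanishing in $B_2$. By Lemma~\ref{lem: interior}, $v$ is smooth in $D$. Fix $\chi_1\in C_c^\infty(B_9)$ equal to $1$ on $B_8$, and $\chi\in C_c^\infty(B_6)$ equal to $1$ on $B_5$.

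Both results will follow from the next proposition.

\begin{proposition}\label{prop: key}
Let $K$ be of class $\cC$, and let $\vphi$ be of class $\cC$ in $B_{20}$. Then $h:=\chi\na w/U$ extends continuously to $\overline D$. If $h(0)\neq0$, then $\gamma$ is of class $\cC$ near $0$.
\end{proposition}

\begin{proof}
Let $\beta:=\beta_0/2$.

\smallskip\noindent\emph{Step 1: The slope of $\G$ as a quotient.}
For $j=1,\dots,n$, the function $u_j:=\pa_j(\chi_1w)$ belongs to $\cV$, and
\[
Lu_j=-\pa_jL\big(\vphi+(1-\chi_1)w\big)\quad\text{in }D .
\]
By Corollary~\ref{cor: Lf}, the right-hand side is of class $\cC$ in the whole ball $B_8$. Remark~\ref{rem: mult} and Proposition~\ref{prop: schauder} show that $h_j=\chi u_j/U\in X_{2\beta}\subset C^{2\beta}(\overline D)$. By Proposition~\ref{prop: holomorphic}, the function $g_j:=L(\chi u_j)$ satisfies $g_j/U\in Y_{2\beta}$. Since $g_j=Lu_j-L((1-\chi)u_j)$, it agrees in $D\cap B_5$ with a function $f_j$ of class $\cC$ in $B_5$.

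Let $z\in\G\cap B_5$ with $h(z)\neq0$, and let $e\cdot h(z)>0$. Then $\pa_ew\ge0$ near $z$, so $w(z-re)=0$ for small $r>0$. Hence $e\cdot\nu(z)\ge0$, where $\nu(z)$ is the inner normal. This holds for every such $e$, so $h(z)$ is a positive multiple of $\nu(z)$. Write $h=(h',h_n)$. As $h(0)\ne0$, there is $r_1\in(0,1)$ such that
\begin{equation}\label{slope}
h_n(x',\gamma(x'))\ge c>0\qquad\text{and}\qquad\na\gamma(x')=-\frac{h'}{h_n}(x',\gamma(x'))\qquad\forall x'\in B'_{r_1}.
\end{equation}
In particular, $\gamma\in C^{1+\beta}(B'_{r_1})$.

\smallskip\noindent\emph{Step 2: Dependence on a change of variables.}
For small $\xi\in\cW$, admissible or not, define
\[
H_j(\xi):=S_\xi\Big(e^{-\rho_\xi}\,\frac{g_j+f_j\circ\Theta-f_j}{U}\Big)\in X_\beta .
\]
Here $f_j\circ\Theta-f_j$ is extended by zero outside $B_2$. By (F3), it is a map of class $\cC$ from $\cW$ to $\Lip$. So $H_j$ is of class $\cC$, by Remark~\ref{rem: mult} and Corollary~\ref{cor: conj}.

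If $\xi$ is admissible, then $g_j+f_j\circ\Theta-f_j=g_j\circ\Theta=L_\xi((\chi u_j)\circ\Theta)$ in $D$, and \eqref{identify} gives $H_j(\xi)=h_j\circ\Theta$. In particular, $H(0)=h$. Therefore
\[
\cN(\xi)(x'):=-\frac{H'(\xi)}{H_n(\xi)}(x',\gamma(x'))
\]
defines a map of class $\cC$ from a neighborhood of $0$ in $\cW$ to $C^\beta(B'_{r_1})$.

\smallskip\noindent\emph{Step 3: Sliding along the free boundary.}
Fix $\omega\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Given $\eta\in C_c^\infty(B'_{r_1})$ and a small $t\in\R^{n-1}$, set
\[
q_t(x'):=\gamma(x'+t\eta(x'))-\gamma(x')\qquad\text{and}\qquad\xi_t:=\Big(\omega(x_n)\big(t\eta(x'),q_t(x')\big)\Big)^* .
\]
By \eqref{star}, $\xi_t\in\cW$, and it is a bounded linear function of $(t\eta,q_t)\in\Lip$. Since $\gamma\in C^1$, we have $\xi_t\to0$ in $\cW$ as $t\to0$.

The homeomorphism $\Theta_t:=\mathrm{Id}+\xi_t$ fixes the complement of $B_2$, and it sends $(x',\gamma(x'))\in\G\cap B_2$ to $(x'+t\eta,\gamma(x'+t\eta))$. So it maps $\pa D$ onto itself. As it fixes some points of $D$, it maps $D$ onto $D$. Thus $\xi_t$ is admissible, and \eqref{slope} gives
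\begin{equation}\label{fixed}
\na\gamma(x'+t\eta(x'))=\cN(\xi_t)(x')\qquad\forall x'\in B'_{r_1}.
\end{equation}

\smallskip\noindent\emph{Step 4: Smoothness.}
Suppose that $\gamma\in C^{1+\mu}_{\rm loc}(B'_{r_1})$, with $\mu>0$ and $\mu\notin\N$. Then $t\mapsto q_t\in\Lip$ is $C^\mu$, and so is $t\mapsto\xi_t\in\cW$. Hence both sides of \eqref{fixed} are $C^\mu$ functions of $t$ with values in $C^\beta$.

Let $\Delta_t$ be the difference operator with step $t$, and let $k>\mu$ be an integer. On a ball where $\eta=1$, we deduce that $\|\Delta_t^k\na\gamma\|_{C^\beta}\le C|t|^\mu$. On any smaller ball, therefore,
\[
|\Delta_t^{k+1}\na\gamma|\le C|t|^{\mu+\beta}\qquad\text{for small }t.
\]
Since $\eta$ is arbitrary, the characterization of Zygmund spaces by differences \cite{Tr} shows that $\gamma\in C_*^{1+\mu+\beta}$ locally in $B'_{r_1}$. By iteration, $\gamma\in C^\infty(B'_{r_1})$.

\smallskip\noindent\emph{Step 5: Gevrey and analytic bounds.}
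Let $\cC=G^\tau$. Take $\eta\in C_c^\infty(B'_\ell)$ equal to $1$ on $B'_{\ell/2}$, where $\ell<r_1$ will be chosen below. Fix a unit vector $e\in\R^{n-1}$. For $t\in\R$, consider the smooth curve $\mathbf x$ in $\R\times\cW$ and the map $F$ given by
\[
\mathbf x(t):=(t,\xi_{te}),\qquad F(t,\xi):=\cN(\xi)+t\,(e\cdot\cN(\xi))\na\eta\in C^\beta(B'_{r_1}).
\]
Then $F$ is of class $G^\tau$, and $F(\mathbf x(t))=\na q_{te}+\na\gamma$ by \eqref{fixed}.

Let $k\ge2$, and denote the $k$th derivative at $t=0$ by a superscript $(k)$. We have $q^{(k)}=\eta^k\pa_e^k\gamma$, $\mathbf x^{(k)}=(0,\xi^{(k)})$, and $DF(0,0)\mathbf x^{(k)}=D\cN(0)\xi^{(k)}$. Since $q^{(k)}$ is supported in $B'_\ell$,
\[
\|\xi^{(k)}\|_\cW\le C\|\na q^{(k)}\|_{L^\infty}\le C_3\ell^\beta\|\na q^{(k)}\|_{C^\beta}=C_3\ell^\beta\|(F\circ\mathbf x)^{(k)}\|_{C^\beta}.
\]
Neither $C_3$ nor $\cN$ depends on $k$, $\ell$, or $\eta$. Fix $\ell$ with $C_3\ell^\beta\|D\cN(0)\|\le1/2$. Absorbing the linear term, we obtain
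\[
\|\mathbf x^{(k)}\|\le C\big\|(F\circ\mathbf x)^{(k)}-DF(0,0)\mathbf x^{(k)}\big\|\qquad\forall k\ge2 .
\]
By Lemma~\ref{lem: majorant}, $\|\xi^{(k)}\|_\cW\le C^{k+1}k!^\tau$, uniformly in $e$. On $\G\cap B_2$, we have $\xi^{(k)}=(0,q^{(k)})$. Hence $|\pa_e^k\gamma|\le C^{k+1}k!^\tau$ in $B'_{\ell/2}$. By polarization, which costs a factor $k^k/k!\le C^k$, the same bound holds for $D^k\gamma$.
\end{proof}

For even kernels we use the following result \cite[Theorem 1.1]{RW}; see \cite{RS1} for the homogeneous case. Let $K$ be even and comparable to $|y|^{-n-2s}$, let $b=0$, and let $D$ be a $C^{1,\sigma}$ domain. A bounded weak solution of $Lu=f\in L^\infty(D)$ that vanishes outside $D$ is $C^s$ up to the boundary. If $u,f\ge0$ and $u\not\equiv0$, then $u\ge cd^s$. The weak solution with $f=\zeta$ thus lies in $\cV$, and so it equals $U$. In the setting of Theorem~\ref{thm: main}, we therefore have
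\begin{equation}\label{ds}
U\approx d^s\quad\text{in }D .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm: main}(i)]
If $h(0)=0$, then \eqref{ds} gives $|\na w|=o(|x|^s)$, and so $\sup_{B_r}w=o(r^{1+s})$. This contradicts Definition~\ref{def: regular}. Hence Proposition~\ref{prop: key} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: general}]
Let $u:=\pa_n(\chi_1w)\in\cV$. We saw in Step 1 that $|Lu|\le C$ in $D\cap B_7$. By \eqref{nondeg}, $u_-\le C\min\{|x|,1\}$. Since $\kappa<\min\{1,2s\}$, it follows that
\[
T(u_-;0,r)+r^{2s}=o(r^\kappa)\qquad\text{as }r\to0.
\]
On the other hand, integrating along vertical segments and using Lemma~\ref{lem: comparison}(a),
\[
\sup_{B_r}w\le Cr\sup_{B_{2r}}u_+\le Cr\big(T(u_+;0,r)+r^{2s}\big).
\]
By \eqref{nondeg}, $T(u_+;0,r)\ge cr^\kappa$ along a sequence $r\to0$. For a small $r$ in this sequence, Lemma~\ref{lem: signed} bounds $u/U$ below by a positive constant in $D\cap B_{r/8}$. Thus $h_n(0)>0$, and Proposition~\ref{prop: key} applies.
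\end{proof}

\section{The Low Regularity Case: Proof of Theorem~\ref{thm: main}(ii)}\label{sec: low}

We keep the normalizations of Section~\ref{sec: main}, take $\cC=C^\infty$, and recall \eqref{ds}. To avoid a loss of derivatives, we treat $\na\vphi$ as exterior data rather than moving it to the right-hand side. We need the following lemma, which is in the spirit of \cite{LO} and is proved in the Appendix.

\begin{lemma}\label{lem: composition}
Let $0<a<1$, let $\mu>0$ with $\mu\notin\N$, and let $\phi\in C_*^{a+\mu}(\R^n)$. Suppose that $t\mapsto\xi_t$ is $C^\mu$ with values in $\Lip$, and Lipschitz with values in $L^\infty$. Then $t\mapsto\phi\circ(\mathrm{Id}+\xi_t)$ is $C^\mu$ with values in $C^a(\R^n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm: main}(ii)]
Fix $\beta>0$ with $2\beta<\min\{\beta_0,s,1-s,\theta-1\}$ and $\theta-1-\beta\notin\N$. Let $\beta\le\beta'\le2\beta$, $\phi\in C^{s+\beta'}(\R^n)$, and $P\in\fL$. To estimate $|P\phi^*|_{1-s,x}$, write $P\phi^*=P(\phi^*-\phi^*(x))$ and use \eqref{star} together with $s+\beta'<2s$. By \eqref{ds}, this gives
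\begin{equation}\label{Pphi}
\|P\phi^*/U\|_{Y_{\beta'}}\le C\|P\|_\fL\|\phi\|_{C^{s+\beta'}}.
\end{equation}

\smallskip\noindent\emph{Step 1: The quotient.}
Let $\phi_j:=\pa_j(\chi_1\vphi)\in C_*^{\theta-1+s}(\R^n)$ and $u_j:=\pa_j(\chi_1v)-\phi_j^*$. Then $u_j\in\cV$, and
\[
Lu_j=-\pa_jL((1-\chi_1)v)-L\phi_j^*\quad\text{in }D.
\]
The first term is smooth in $B_8$. So \eqref{Pphi} and Proposition~\ref{prop: schauder} give $h_j:=\chi u_j/U\in X_{2\beta}$. By \eqref{star} and \eqref{ds}, $h=\na w/U+O(d^{2\beta})$ in $D\cap B_5$. Hence $\na w/U$ is continuous up to $\G\cap B_5$, with boundary values $h$. Exactly as in Section~\ref{sec: main}, it follows that $h(0)\neq0$, that \eqref{slope} holds, and that $\gamma\in C^{1+\beta}(B'_{r_1})$.

Set
\[
V_j:=\chi u_j+\phi_j^*=\pa_j(\chi_1v)-(1-\chi)u_j\qquad\text{and}\qquad g_j:=LV_j.
\]
The first expression for $V_j$ shows that $g_j/U\in Y_{2\beta}$. The second shows that $g_j$ agrees in $D\cap B_5$ with a function $f_j\in C^\infty(B_5)$.

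Let $\xi_t$ and $\Theta_t$ be as in Step 3 of the proof of Proposition~\ref{prop: key}. Since $V_j=\phi_j$ outside $D$, the function $Z:=V_j\circ\Theta_t-(\phi_j\circ\Theta_t)^*$ belongs to $\cV$. It satisfies $L_{\xi_t}Z=UF_j(t)$, where
\[
F_j(t):=\frac{g_j+f_j\circ\Theta_t-f_j-L_{\xi_t}(\phi_j\circ\Theta_t)^*}{U}\in Y_{2\beta}.
\]
Moreover, $Z=(\chi u_j)\circ\Theta_t+O(d^{s+2\beta})$ and $U\circ\Theta_t\approx d^s$. Let $M(t)$ denote multiplication by $e^{-\rho_{\xi_t}}=U/(U\circ\Theta_t)$. Then \eqref{identify} gives
\begin{equation}\label{trace}
h_j\circ\Theta_t=S_{\xi_t}\big(M(t)F_j(t)\big)\quad\text{on }\pa D .
\end{equation}

\smallskip\noindent\emph{Step 2: Iteration.}
Suppose that $\gamma\in C^{1+\mu}_{\rm loc}(B'_{r_1})$, where $\mu=k+\mu'\le\theta-1-\beta$, $k\ge0$ is an integer, and $0<\mu'<1$. Then $t\mapsto\xi_t$ is $C^\mu$ into $\cW$ and Lipschitz into $L^\infty$. Fix $0<\vep<\min\{\mu',\beta\}$. Apply Lemma~\ref{lem: composition} to $\phi_j$ with the pairs of exponents $(s+\beta,\mu)$ and $(s+\beta+\vep,\mu-\vep)$, and use \eqref{Pphi}. We find that $F:=F_j$ is $C^\mu$ into $Y_\beta$ and $C^{\mu-\vep}$ into $Y_{\beta+\vep}$. By Remark~\ref{rem: mult}, $M$ is $C^\mu$ into $\mathcal B(Y_{\beta+\vep},Y_\beta)$ for small $t$. By \eqref{ds} and \eqref{U1}, $M(t)$ is also uniformly bounded on $Y_\beta$.

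We claim that $MF$ is $C^\mu$ into $Y_\beta$. It is $C^k$, and by the Leibniz rule its $k$th derivative is a sum of terms $D^iM\,D^{k-i}F$. If $i\ge1$, then $D^{k-i}F$ is Lipschitz into $Y_{\beta+\vep}$, so the term is $C^{\mu'}$ into $Y_\beta$. For $i=0$, we write
\[
M(t)D^kF(t)-M(\bar t)D^kF(\bar t)=M(t)\big(D^kF(t)-D^kF(\bar t)\big)+\big(M(t)-M(\bar t)\big)D^kF(\bar t).
\]
The first summand is $O(|t-\bar t|^{\mu'})$ in $Y_\beta$ because $M(t)$ is bounded on $Y_\beta$. So is the second, because $D^kF$ is bounded in $Y_{\beta+\vep}$. This proves the claim.

By \eqref{trace}, Corollary~\ref{cor: conj}, and \eqref{slope}, the map $t\mapsto\na\gamma(\cdot+t\eta)$ is $C^\mu$ with values in $C^\beta(B'_{r_1})$. As in Step 4 of the proof of Proposition~\ref{prop: key}, we conclude that $\gamma\in C_*^{1+\mu+\beta}$ locally in $B'_{r_1}$. We start from $\mu=\beta$ and decrease $\mu$ slightly whenever it is an integer. After finitely many steps we may take $\mu=\theta-1-\beta$, and this gives $\gamma\in C_*^\theta$.
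\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem: change}]
Adding a constant to $\xi$ does not change $L_\xi$, so let $\xi(0)=0$. Take $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$. For $x\in B_1$,
\[
L_\xi((1-\chi)f)(x)=-\int(1-\chi(y))f(y)\,K(\Theta(y)-\Theta(x))\det D\Theta(y)\d y .
\]
By (F3), the map $\xi\mapsto|y|^{n+2s}K(\Theta(y)-\Theta(\cdot))\det D\Theta(y)\in\Lip(B_1)$ is of class $\cC$, uniformly for a.e.\ $|y|\ge2$. By (F2), this takes care of $(1-\chi)f$.

The function $L_\xi(\chi f)$ on $B_1$ depends only on the restriction of $\xi$ to $B_3$. Multiplying $\xi$ by a cutoff, we are reduced to the case in which $f\in C^{1+s}(\R^n)$ and $\xi$ is small in $C^3(\R^n)$.

\smallskip\noindent\emph{Step 1: The coefficients.}
Let $A=A(x,z):=\int_0^1D\Theta(x+tz)\d t$, so that $\Theta(x+z)-\Theta(x)=Az$, and let $k(x,z):=K(Az)\det D\Theta(x+z)$. Changing variables in \eqref{L} and collecting the terms that are linear in $\na f(x)$, we get for each $r\le1$
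\begin{equation}\label{form}
L_\xi f(x)=\int\big(f(x)-f(x+z)+\na f(x)\cdot z\1_{\{|z|<r\}}\big)k(x,z)\d z+\mathbf b_r(x)\cdot\na f(x)
\end{equation}
with some vector field $\mathbf b_r$. We claim that $\xi\mapsto(k,(\mathbf b_r)_{r\le1})$ is of class $\cC$ for the norm
\begin{equation}\label{coefnorm}
\sup_{z\ne0}|z|^{n+2s}\|k(\cdot,z)\|_{\Lip}+\sup_{r\le1}r^{2s-1}\|\mathbf b_r\|_{\Lip}.
\end{equation}
The functions $A\mapsto|z|^{n+2s}K(Az)$ are of class $\cC$ near the identity matrix, uniformly in $z$. So the claim for $k$ follows from (F1)--(F3).

To compute $\mathbf b_r$, we use the analytic test function $\psi_r(y):=y\exp(-y\cdot y/r^2)$. By \eqref{K}, the vector $c_r:=L\psi_r(0)$ satisfies $|c_r|\le Cr^{1-2s}$. Applying \eqref{form} to the components of $\psi_r(\Theta(\cdot)-\Theta(x))$, we obtain
\[
D\Theta(x)\mathbf b_r(x)=c_r+\int\big(\psi_r(Az)-D\Theta(x)z\1_{\{|z|<r\}}\big)k(x,z)\d z .
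\]
For fixed $z$, the expression in parentheses extends holomorphically to small complex $\xi\in C^3$, with values in $\Lip$ as a function of $x$. If $|z|<r$, it equals $(\psi_r(Az)-Az)+(A-D\Theta(x))z$, and its norm is at most $C|z|^2/r$. If $|z|\ge r$, its norm is at most $Cr$, because $\operatorname{Re}(Az\cdot Az)\ge|z|^2/2$. Since
\[
\int\min\{|z|^2/r,\,r\}\,|z|^{-n-2s}\d z\le Cr^{1-2s},
\]
the claim for $\mathbf b_r$ follows from (F1) and (F2).

\smallskip\noindent\emph{Step 2: The operator.}
The pairs $(k,(\mathbf b_r))$ for which the right-hand side of \eqref{form} does not depend on $r$ form a closed subspace. On this subspace, \eqref{form} defines an operator $P$ that is linear in the pair. It remains to bound $\|Pf\|_{C^{1-s}}$ when \eqref{coefnorm} and $\|f\|_{C^{1+s}}$ are at most $1$.

Taking $r=1$ gives $|Pf|\le C$. To estimate $Pf(x)-Pf(\bar x)$, take $r=|x-\bar x|\le1$. At each of the two points, the integral over $\{|z|<r\}$ is at most $C\int_{B_r}|z|^{1-n-s}\d z=Cr^{1-s}$. The drift terms differ by at most $Cr^{1-2s}r^s$. For $|z|\ge r$, the two integrands differ by at most $Cr|z|^s|z|^{-n-2s}$, and the integral of this bound is $Cr^{1-s}$.
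\end{proof}

The next lemma is the classical method of majorants.

\begin{lemma}\label{lem: majorant}
Let $\mathbf x$ be a smooth curve in a Banach space, and let $F$ be of class $G^\tau$ near $\mathbf x(0)$. Assume that
\[
\|\mathbf x^{(k)}(0)\|\le C_0\big\|(F\circ\mathbf x)^{(k)}(0)-DF(\mathbf x(0))\mathbf x^{(k)}(0)\big\|\qquad\forall k\ge2.
\]
Then $\|\mathbf x^{(k)}(0)\|\le C^{k+1}k!^\tau$ for all $k\geq1$, where $C$ depends only on $C_0$, a bound for $\|\mathbf x'(0)\|$, and the Gevrey constant of $F$.
\end{lemma}

\begin{proof}
Let $a_k:=\|\mathbf x^{(k)}(0)\|/k!^\tau$, and let $\|D^jF\|\le A^{j+1}j!^\tau$. If $k_1+\dots+k_j=k$ with all $k_i\ge1$, then $j!\,k_1!\cdots k_j!\le k!$. So the Fa\`a di Bruno formula gives
\begin{equation}\label{faa}
\big\|(F\circ\mathbf x)^{(k)}(0)-DF(\mathbf x(0))\mathbf x^{(k)}(0)\big\|\le k!^\tau\sum_{j=2}^kA^{j+1}\sum_{k_1+\dots+k_j=k}a_{k_1}\cdots a_{k_j}.
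\end{equation}
By the analytic implicit function theorem, the equation $y=a_1t+C_0\sum_{j\ge2}A^{j+1}y^j$ has a solution $y=\sum_{k\ge1}\bar a_kt^k$ with a positive radius of convergence. By induction, $a_k\le\bar a_k$ for every $k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem: composition}]
Let $\phi=\sum_{l\ge0}\phi_l$ be the Littlewood--Paley decomposition, so that $\|D^i\phi_l\|_{L^\infty}\le C_i2^{l(i-a-\mu)}$ and $\|D^i\phi_l\|_{C^a}\le C_i2^{l(i-\mu)}$. Consider $\Phi_l(\xi):=\phi_l\circ(\mathrm{Id}+\xi)$ as a map from a ball of $\Lip$ to $C^a$. Its $i$th derivative is bounded by $C_i2^{l(i-\mu)}$.

Write $\mu=k+\mu'$ with $0<\mu'<1$. Then $\sum_l\Phi_l$ is $C^k$, and the increment of its $k$th derivative between $\xi$ and $\bar\xi$ is at most
\[
C\sum_l\min\big\{2^{-l\mu'},\,2^{l(1-\mu')}\|\xi-\bar\xi\|_{\Lip}\big\}\le C\|\xi-\bar\xi\|_{\Lip}^{\mu'}.
\]
So $\sum_l\Phi_l$ is $C^\mu$. If $\mu>1$, then so is its composition with $t\mapsto\xi_t$.

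Now let $\mu<1$ and $\varrho:=|t-\bar t|\le1$. We have $\|\xi_t-\xi_{\bar t}\|_{L^\infty}\le C\varrho$ and, by interpolation, $\|\xi_t-\xi_{\bar t}\|_{C^a}\le C\varrho^{1-a+a\mu}$. If $2^l\varrho\le1$, the mean value formula gives
\[
\|\Phi_l(\xi_t)-\Phi_l(\xi_{\bar t})\|_{C^a}\le C2^{l(1-\mu)}\varrho+C2^{l(1-a-\mu)}\varrho^{1-a+a\mu}\le C2^{l(1-\mu)}\varrho+C2^{-la\mu}\varrho^\mu .
\]
If $2^l\varrho>1$, we use the bound $C2^{-l\mu}$ instead. The sum over $l$ is at most $C\varrho^\mu$.
\end{proof}

\end{document}
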